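# Perfect cloaking of elastic waves by ordinary isotropic materials

Claude

*Autonomous unpublished manuscript*

**Abstract.** The elastic cloaks of Hu and Liu need a stiffness tensor without the minor symmetries, and no change of variables can avoid leaving classical elasticity. We prove that perfect cloaking is nevertheless possible in classical linear elasticity. At any prescribed frequency and in any dimension $d\ge2$, we construct an exact cloak that hides arbitrary contents. It is isotropic and lossless, and has the same density and Poisson ratio as the background. Only Young's modulus varies; it is bounded below, and smooth off a compact null set near which it may be unbounded. More generally, we determine all boundary responses of such materials. We also construct smooth approximate cloaks for whole frequency bands, and find the sharp minimal thickness of a lossless spherical cloak that works down to zero frequency. The main tool is a closure theorem for elastic energies which extends that of Camar-Eddine and Seppecher to the plane.

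## 1. Introduction

### 1.1 Setting

Let $d\ge 2$. Write $\mathrm{Sym}$ for the symmetric $d\times d$ matrices, $e(u)$ for the symmetric gradient, and $\mathcal R$ for the infinitesimal rigid motions. The background has density $1$ and stiffness
$$\mathsf C_0E=\lambda_0(\operatorname{tr}E)I+2\mu_0E,\qquad \mu_0>0,\quad d\lambda_0+2\mu_0>0 .$$
An *ordinary* material has a positive scalar density $\rho$ and a stiffness $\mathsf C$ that is a positive self-adjoint map of $\mathrm{Sym}$. Thus $\mathsf C$ has all major and minor symmetries. We build with the isotropic materials $\gamma(x)\mathsf C_0$, where the scalar $\gamma$ is the relative Young's modulus. Put
$$a_{\mathsf C}(u,v)=\int \mathsf Ce(u):e(v),\qquad a_\gamma=a_{\gamma\mathsf C_0},\qquad m(u,v)=\int\rho\,u\cdot v .$$
For a form $A$ we write $A(u)=A(u,u)$. The squared frequency is $z=\omega^2\ge0$. Spaces are real and are complexified when needed. Domains are connected.

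A coefficient is *regular* if it is measurable and bounded above and below by positive constants. If $\gamma\ge c>0$ is unbounded, we use the finite-energy space
$$V_\gamma=\{u\in H^1: a_\gamma(u)<\infty\},$$
with norm $(a_\gamma+m)^{1/2}$, for both solutions and test functions. This is the energy obtained as the increasing limit of $a_{\min(\gamma,n)}$. Since $V_\gamma\subset H^1$, it allows no cracks or slipping.

### 1.2 Previous results

Hu and Liu [11] constructed near-cloaks for the Lamé system with error $O(h^d)$ in the regularization parameter $h$, uniformly in the cloaked content. Their stiffness tensor lacks the minor symmetries. Enhanced and static versions appear in [1, 6].

A cloaking change of variables leads to nonsymmetric stress or to Willis couplings [13, 17]. Yavari and Golgoon [21] proved that transformation cloaking is impossible in classical linear elasticity, also at fixed frequency and in statics. Later designs use polar materials [15], or ordinary materials found by symmetrization or numerical optimization [6, 20].

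Camar-Eddine and Seppecher [5] proved that in three dimensions every nonnegative lower semicontinuous quadratic energy vanishing on rigid motions is a limit of isotropic elastic energies. This gives a route to *approximate static* cloaking when $d=3$. In the plane, second-gradient limits are known [3], and the responses of discrete spring–mass networks have been characterized [10]. I know of no planar version of [5].

Smooth isotropic moduli are determined by static boundary data in three dimensions [8, 18]. So a perfect static isotropic cloak cannot be smooth and nondegenerate up to its boundary. For scalar conductivity, nonuniqueness with bounded measurable coefficients was recently obtained in [19].

To my knowledge, no exact cloak made of ordinary elastic materials was known, at any frequency, even allowing anisotropy and singular coefficients.

### 1.3 New results

Let $D\Subset B\Subset\Omega$ be bounded smooth domains with connected boundaries.

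**Theorem 1 (perfect cloak).** *Fix $z\ge0$. There is a function $\gamma\ge c>0$ on $\Omega\setminus\overline D$, equal to $1$ outside $B$ and smooth off two closed hypersurfaces and one arc, with the following property.*

*Give $\Omega\setminus\overline D$ the stiffness $\gamma\mathsf C_0$ and density $1$. Fill $D$ with any bounded stiffness acting on $\mathrm{Sym}$ and any bounded density. Then the finite-energy solutions in this body and the solutions in the homogeneous body have exactly the same restrictions to $\Omega\setminus\overline B$. Each such restriction comes from a solution that vanishes in $D$ if $z>0$, and is rigid in $D$ if $z=0$.*

In particular, the Neumann-to-Dirichlet map equals the free one whenever the latter exists. This is a full elastic cloak in the sense of [11, Definition 3.1]. The content is bonded to the cloak, and there is no lossy layer.

Theorem 1 follows from a complete description of the possible boundary responses.

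**Theorem 2 (all responses).** *Let $G$ be a bounded smooth domain with a regular density $\rho$, and let $z\ge0$. Let $\Sigma$ be a connected set consisting of $\partial G$ and finitely many disjoint smooth arcs that run through $G$ and join components of $\partial G$ transversally. Let $Q$ be a bounded symmetric form on $H=H^{1/2}(\partial G;\mathbb R^d)$. The following are equivalent.*

1. *There are $\gamma\in C^\infty(G\setminus\Sigma)$ with $\gamma\ge c>0$ and a bounded linear map $P:H\to V_\gamma$ such that*
$$\operatorname{tr}Pf=f,\qquad (a_\gamma-zm)(Pf,v)=Q(f,\operatorname{tr}v)\quad\text{for all }v\in V_\gamma.\tag{1.1}$$
2. *If $z>0$, $Q$ is the sum of a coercive form and a compact form. If $z=0$, $Q(\mathcal R,\cdot)=0$ and $Q$ is coercive on $H/\mathcal R$.*

Next we consider nonsingular materials and bands of frequencies. Let $\Lambda(z)$ be the Dirichlet-to-Neumann map on $\partial\Omega$, and let $\Lambda_0(z)$ be that of the homogeneous body. We use the operator norm $H^{1/2}\to H^{-1/2}$.

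Let $I\subset[0,\infty)$ be compact and contain no Dirichlet eigenvalue of the homogeneous body. Say that *the cavity $D$ can be cloaked on $I$* if the following holds for every $\varepsilon>0$. There are positive $\gamma,\rho\in C^\infty(\overline\Omega\setminus D)$, equal to $1$ outside $B$, such that the problem with $\partial D$ traction-free is uniquely solvable for all $z\in I$ and
$$\sup_{z\in I}\|\Lambda(z)-\Lambda_0(z)\|\le\varepsilon .$$

**Theorem 3 (broadband cloaking).**

*(a) If $0\notin I$, the cavity can be cloaked on $I$. Moreover, let $D'\Subset D$ and fill $D\setminus D'$ with stiffness $h\mathsf C_0$ and density $h(1+i)$. For small $h>0$ the error is at most $2\varepsilon$, simultaneously for all contents of $D'$ with regular stiffness and bounded density of nonnegative imaginary part.*

*(b) Suppose $I\supset[0,z_0]$ for some $z_0>0$, and let $D,B$ be concentric balls of radii $R_1<R_2$. The cavity can be cloaked on $I$ if and only if*
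$$\frac{R_1}{R_2}\le\sqrt{\frac d{d+2}} .$$
*The condition remains necessary if all regular ordinary materials, including anisotropic ones, are allowed.*

The main tool is the closure theorem of Section 2. Its proof uses materials that are stiff in one strain direction, an idea of Milton and Cherkaev [14] that Norris [16] combined with divergence-free stress fields. Building an energy by adding elementary interactions follows [5]. The lossy layer in Theorem 3(a) adapts [11, 12]. The new ingredients are a flexible self-stressed network that works in the plane, and an iteration that turns approximate realizations into an exact one.

## 2. The closure theorem

Let $O$ be a bounded smooth domain and $V=H^1(O;\mathbb R^d)$. For quadratic forms $V\to[0,\infty]$ with a common lower bound $c\|e(u)\|_{L^2}^2$, write $A_n\to A$ for Γ-convergence in the weak topology. This means:

- $u_n\rightharpoonup u$ implies $\liminf A_n(u_n)\ge A(u)$;
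- every $u$ has a *recovery sequence* $u_n\rightharpoonup u$ with $A_n(u_n)\to A(u)$.

By Korn's inequality and Rellich's theorem, this is also Γ-convergence and Mosco convergence in $L^2$, with the forms extended by $+\infty$.

We use these standard facts [7]. The convergence is metrizable, so diagonal arguments are valid. Limits are lower semicontinuous quadratic forms. An increasing sequence of such forms converges to its supremum. Adding a weakly continuous form preserves convergence. Finally, $a_{\gamma_n}\to a_\gamma$ if the $\gamma_n$ are uniformly regular and converge to $\gamma$ almost everywhere.

Let $U\subset O$ be nonempty, open and connected. A *$U$-form* is a lower semicontinuous quadratic form $b:V\to[0,\infty]$ that vanishes at every field whose restriction to $U$ is rigid. For regular $\gamma$, let $\mathcal S(\gamma,U)$ be the set of regular $\gamma'\ge\gamma$ that equal $\gamma$ outside a compact subset of $U$.

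**Theorem 4.** *The limits of sequences $a_{\gamma_n}$ with $\gamma_n\in\mathcal S(\gamma,U)$ are exactly the forms $a_\gamma+b$, where $b$ is a $U$-form. If $\gamma$ is smooth, the $\gamma_n$ can be taken smooth.*

Thus stiffening alone produces every admissible nonlocal interaction, even in the plane. By contrast, limits of uniformly coercive planar conductivity energies are local [4].

### 2.1 Laminates that are stiff in one direction

Layering tensors $\mathsf C_i$ with normal $n$ and volume fractions $\theta_i$ gives the tensor
$$\mathsf CE:E=\min_{\sum\theta_ic_i=0}\ \sum_i\theta_i\,\mathsf C_i(E+c_i\odot n):(E+c_i\odot n),\tag{2.1}$$
where $c_i\in\mathbb R^d$ and $\odot$ is the symmetrized tensor product. A *laminate* is a tensor obtained from the materials $t\mathsf C_0$, $t\ge1$, by finitely many such operations. By Jensen's inequality every laminate is $\ge\mathsf C_0$.

We use the standard consequence of the lamination formula and the locality of homogenization [2]. Suppose $\mathsf C=\gamma\mathsf C_0$ outside finitely many disjoint cubes compactly contained in $U$, and $\mathsf C$ is $(\sup\gamma)$ times a laminate on each cube. Then $a_{\mathsf C}$ is a limit of forms $a_{\gamma_n}$ with $\gamma_n\in\mathcal S(\gamma,U)$.

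**Lemma 5.** *For each $T\in\mathrm{Sym}$ there is a laminate $\mathsf C_T$ with*
$$\mathsf C_TE:E\asymp|E|^2+(T:E)^2,$$
*where the constants depend only on $d$ and $\mathsf C_0$.*

*Proof.* Call a subspace $L\subset \mathrm{Sym}$ *attainable* if for each $s\ge0$ some laminate has energy $\asymp|E|^2+s|P_LE|^2$, uniformly in $s$. Here $P_L$ is the orthogonal projection. Both $\{0\}$ and $\mathrm{Sym}$ are attainable.

If $L_1,L_2$ are attainable, so is
$$L_1*_nL_2=\{S_1+S_2:\ S_i\in L_i,\ S_1n=S_2n\}.$$
Indeed, (2.1) with equal fractions gives an energy $\asymp |E|^2+s\,q(E)$, where
$$q(E)=\min_c\ |P_{L_1}(E+c\odot n)|^2+|P_{L_2}(E-c\odot n)|^2 ,$$
because a minimizer $c$ can be chosen linear in $E$. Now $q(E)=0$ exactly when some $c$ satisfies $(S_1+S_2):E=-c\cdot(S_1-S_2)n$ for all $S_i\in L_i$. This is equivalent to $E\perp L_1*_nL_2$.

Repeated use of $L*_n\{0\}=\{S\in L:Sn=0\}$ shows that $\mathrm{Sym}(F)$ is attainable for each subspace $F\subset\mathbb R^d$. If $p,p'$ span a plane $F$ and $n\in F$ is normal to $p'$, then
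$$\mathbb R\,p\otimes p\ *_n\ \mathrm{Sym}(F)=\operatorname{span}(p\otimes p,\ p'\otimes p').$$
Take $p=e_1+e_j$ and $p'=e_1+\alpha e_j$, with $j\ge2$ and $\alpha\ne0,1$. The matrices in this span with $Se_1\parallel e_1$ are the multiples of $e_1\otimes e_1-\alpha e_j\otimes e_j$. Apply $*_{e_1}$ with $\mathbb R\,e_1\otimes e_1$, and choose $\alpha=\mp2(d-1)$. This shows that the lines spanned by
$$S_j^\pm=e_1\otimes e_1\pm(d-1)e_j\otimes e_j$$
are attainable.

After a rotation, $T=\tau\bar S$ with $\bar S=\operatorname{diag}(1,t_2,\dots,t_d)$ and $|t_j|\le1$. Then
$$\bar S=\sum\theta_j^\pm S_j^\pm,\qquad \theta_j^\pm=\frac{1\pm t_j}{2(d-1)}.$$
Layer the corresponding laminates with $s=\tau^2$, these fractions, and normal $e_1$. Since $S_j^\pm:(c\odot e_1)=c\cdot e_1$, Jensen's inequality in (2.1) gives the lower bound. The choice $c_j^\pm=((\bar S-S_j^\pm):E)\,e_1$ gives the upper bound. ∎

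### 2.2 A flexible self-stressed network

**Lemma 6.** *Let $Z\subset\eta\mathbb Z^d$ be finite and connected by nearest-neighbour steps, and put $N=\bigcup_{p\in Z}B(p,2\eta/3)$. There are $S\in C_c^\infty(N;\mathrm{Sym})$ with $\operatorname{div}S=0$, and a connected open set $W\subset N$ containing every $B(p,\eta/4)$, with these properties.*

*(a) Every $g\in L^2$ supported in $W$ with $\int g=0$ is an $L^2$ limit of functions $S:e(w)$ with $w\in C_c^\infty(\mathbb R^d;\mathbb R^d)$.*

*(b) For each smooth $u$ with bounded gradient there is a smooth $v$, equal to $u$ outside $N$, with*
$$S:e(v)=0,\qquad \eta^{-1}|v-u|+|\nabla v|\le C_d\|\nabla u\|_\infty .$$

*Proof.* By scaling, take $\eta=1$. Choose a smooth $s(r)$ that equals $1$ for $r\le1/4$, is positive for $r<3/5$, and vanishes for $r\ge3/5$. With $r=|x|$ and $\hat x=x/r$, set
$$S_0=s\,\hat x\otimes\hat x+\Big(s+\frac{rs'}{d-1}\Big)(I-\hat x\otimes\hat x),\qquad S=\sum_{p\in Z}S_0(\cdot-p).$$
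A radial tensor with radial and tangential eigenvalues $s,\tilde s$ has divergence $(s'+(d-1)(s-\tilde s)/r)\hat x$. Hence $\operatorname{div}S=0$. Also $S=I$ on each $B(p,1/4)$.

(a) Let $p$ and $p+\xi$ be neighbours in $Z$. The vector field $X=S\xi$ is smooth, compactly supported and divergence-free. On the segment $[p,p+\xi]$ it is a positive multiple of $\xi$. Its flow therefore carries $p$ to $p+\xi$ in finite time. The set swept out by $B(p,1/4)$ during that time is open and connected. Let $W$ be the union of these sets and the balls $B(p,1/4)$.

Suppose $t\in L^2$ is orthogonal to all $S:e(w)$. Then $t$ is constant on each $B(p,1/4)$, since $S=I$ there. Taking $w=\varphi\xi$ gives $\int t\,X\cdot\nabla\varphi=0$ for all test functions $\varphi$. So $t$ is invariant under the measure-preserving flow of $X$. Hence $t$ is constant on $W$, and $\int tg=0$. This proves (a).

(b) For each signed coordinate vector $\xi$, let $K_\xi$ be the cone over $\overline{B(\xi,2/3)}$. These cones meet only at $0$, since $2/3<1/\sqrt2$. Choose a smooth function $\chi_\xi$ on $\mathbb R^d$ which, for $|x|\ge1/4$, is homogeneous of degree zero, equals $1$ on $K_\xi$, and vanishes on the other cones. For $c\in\mathbb R^d$ define
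$$\Phi_\xi(x)c=\frac1{d-1}\operatorname{div}\big(\chi_\xi(x)(c\otimes x-x\otimes c)\big),$$
with the divergence taken by rows.

This field is divergence-free, because the matrix is antisymmetric. For $|x|>1/4$ it has zero radial derivative, equals $c$ inside $K_\xi$, and vanishes inside the other cones. The expression $S_0:e(w)$ is a combination of $\operatorname{div}w$ and $\hat x\cdot\partial_rw$, and equals $\operatorname{div}w$ for $|x|\le1/4$. Therefore $S_0:e(\Phi_\xi c)=0$.

On $B(p,2/3)$ put
$$\tilde v(x)=u(p)+\sum_\xi\Phi_\xi(x-p)\big(u(p+\xi/2)-u(p)\big).$$
Only neighbouring balls overlap. On an overlap, both formulas equal the value of $u$ at the midpoint of the two centres. Thus $\tilde v$ is smooth on $N$, satisfies $S:e(\tilde v)=0$, and obeys the required bounds. Take $v=u+\zeta(\tilde v-u)$, where $\zeta\in C_c^\infty(N)$ equals $1$ near $\operatorname{supp}S$ and $|\zeta|+|\nabla\zeta|\le C_d$. ∎

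### 2.3 One nonlocal constraint

Let $F_U\subset V^*$ consist of the functionals that vanish on all fields rigid on $U$. The functionals
$$f_\sigma(u)=\int\sigma:e(u),\qquad\sigma\in C_c^\infty(U;\mathrm{Sym}),$$
are dense in $F_U$. This follows from Hahn–Banach, because a field annihilated by all of them is rigid on the connected set $U$.

Let $\mathcal K$ be the Γ-closure of $\{a_{\gamma'}:\gamma'\in\mathcal S(\gamma,U)\}$. Let $a_\gamma^f$ equal $a_\gamma$ on $\ker f$ and $+\infty$ elsewhere.

**Lemma 7.** *$a_\gamma^f\in\mathcal K$ for every $f\in F_U$.*

The idea is to impose the local constraint $(\sigma+\lambda S):e(u)=0$. Integration gives the nonlocal constraint $f_\sigma(u)=0$. Lemma 6 shows that, for large $\lambda$ and a sparse network, no other constraint survives in the limit.

*Proof.* We may assume $f\neq0$. Norm convergence $f_n\to f$ implies $a_\gamma^{f_n}\to a_\gamma^f$: if $f(u')=1$, a recovery sequence for $u\in\ker f$ is $u-f_n(u)u'/f_n(u')$. So we may assume $f(u)=\int h\cdot u$, where $h\perp\mathcal R$ is smooth and compactly supported in a connected open set $U'\Subset U$.

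*Step 1: moving the load onto a sparse network.* Fix an integer $\ell$. Take the closed cubes of the grid $\ell\eta\mathbb Z^d$ that meet $\overline{U'}$, and let $Z$ consist of the points of $\eta\mathbb Z^d$ on their edges. This set is connected. For small $\eta$, Lemma 6 gives $N\Subset U$ with $|N|\le C\ell^{1-d}$.

Let $\psi_\eta$ be the indicator of $\bigcup_{p\in\ell\eta\mathbb Z^d}B(p,\eta/4)$ divided by its mean. As $\eta\to0$ with $\ell$ fixed, $\psi_\eta\rightharpoonup1$ weakly-∗ in $L^\infty$. Choose $r_\eta\in\mathcal R$ so that
$$h_\eta=\psi_\eta1_{U'}(h-r_\eta)\perp\mathcal R .$$
Then $r_\eta\to0$ and $h_\eta\rightharpoonup h$ in $L^2$, so $h_\eta\to f$ in $V^*$. Since $h_\eta$ vanishes outside $W$, it belongs to $F_W$.

Letting $\ell\to\infty$ and using density in $F_W$, we obtain networks $(N_n,W_n,S_n)$ and $\sigma_n\in C_c^\infty(W_n;\mathrm{Sym})$ with
$$|N_n|\to0,\qquad f_n:=f_{\sigma_n}\to f\ \text{ in }V^* .$$

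*Step 2: test fields.* Let $(u^j)$ be a dense sequence in $\ker f$ consisting of restrictions of fields in $C_c^\infty(\mathbb R^d)$. Take another such field $u'$ with $f(u')=1$. Lemma 6(b) gives approximations of $u^j$ and $u'$ that converge strongly in $V$, since $|N_n|\to0$. Subtracting a vanishingly small multiple of the second from the first gives, for large $n$,
$$v_n^j\to u^j\text{ in }V,\qquad S_n:e(v_n^j)=0,\qquad f_n(v_n^j)=0 .$$
By Lemma 6(a), for $j\le n$ there is $w_n^j$ with
$$\|\sigma_n:e(v_n^j)+S_n:e(w_n^j)\|_{L^2}\le n^{-2}.$$
Choose $\lambda_n$ so large that $\|w_n^j\|_V+\|\sigma_n:e(w_n^j)\|_{L^2}\le\lambda_nn^{-2}$ for all $j\le n$. Put
$$T_n=n(\sigma_n+\lambda_nS_n),\qquad u_n^j=v_n^j+w_n^j/\lambda_n .$$
Then $u_n^j\to u^j$ in $V$, and $\|T_n:e(u_n^j)\|_{L^2}\le2/n$ for $j\le n$.

*Step 3: the material.* Cover $\operatorname{supp}T_n$ by finitely many grid cubes inside $N_n$, so small that $T_n$ oscillates by at most $1$ on each. On a cube with centre $x$ put $\mathsf C_n=(\sup\gamma)\,\mathsf C_{T_n(x)}$. Elsewhere put $\mathsf C_n=\gamma\mathsf C_0$. Then $a_{\mathsf C_n}\in\mathcal K$ and $a_{\mathsf C_n}\ge a_\gamma$. By Lemma 5, with $C$ independent of $n$,
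$$C^{-1}\|T_n:e(u)\|_{L^2}^2\le a_{\mathsf C_n}(u)\le a_\gamma(u)+C\int_{N_n}|e(u)|^2+C\|T_n:e(u)\|_{L^2}^2 .$$

Since $S_n$ is compactly supported and divergence-free, $\int T_n:e(u)=nf_n(u)$. Hence $a_{\mathsf C_n}(u)\ge cn^2f_n(u)^2$. Every weak limit of fields of bounded energy therefore lies in $\ker f$, which proves the lower Γ-limit inequality.

The upper bound gives $a_{\mathsf C_n}(u_n^j)\to a_\gamma(u^j)$. By density, every element of $\ker f$ has a recovery sequence. ∎

### 2.4 Proof of Theorem 4

*One square.* Let $f\in F_U$. The space $F_U$ is an infinite-dimensional subspace of the dual of the Hilbert space $(V/\mathcal R,a_\gamma)$. We can therefore choose $w_n\rightharpoonup0$ in $V$ with $a_\gamma(w_n)=1$ and $g_n:=a_\gamma(w_n,\cdot)\in F_U$. We claim that
$$a_\gamma^{f+g_n}\to a_\gamma+f^2 .$$
If $u_n\rightharpoonup u$ and $(f+g_n)(u_n)=0$, then $g_n(u_n-u)\to-f(u)$. By Cauchy–Schwarz,
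$$a_\gamma(u_n)=a_\gamma(u)+a_\gamma(u_n-u)+o(1)\ge a_\gamma(u)+f(u)^2+o(1).$$
A recovery sequence is $u-t_nw_n$ with $t_n=(f+g_n)(u)/(1+f(w_n))$. Thus $a_\gamma+f^2\in\mathcal K$.

*Finite sums.* Suppose $a_{\gamma_n}\to a_\gamma+b$ with $\gamma_n\in\mathcal S(\gamma,U)$. Applying the previous step to $\gamma_n$ shows $a_{\gamma_n}+f^2\in\mathcal K$. Since $f^2$ is weakly continuous, $a_\gamma+b+f^2\in\mathcal K$. By induction we obtain all finite sums of squares.

*General forms.* Taking an operator square root and an orthonormal basis writes a bounded $U$-form as $b=\sum_jf_j^2$. Each $f_j$ lies in $F_U$, since $f_j^2\le b$. So $a_\gamma+b\in\mathcal K$ by monotone convergence. A general $U$-form is the increasing limit of the bounded $U$-forms $\inf_v\{b(v)+k\|u-v\|_V^2\}$.

Conversely, every $A\in\mathcal K$ satisfies $A\ge a_\gamma$, with equality on fields rigid on $U$. So $A-a_\gamma$ is a $U$-form. For the smoothness statement, mollify $\gamma_n-\gamma$ and take a diagonal sequence. ∎

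**Corollary 8.** *In every dimension $d\ge2$, each lower semicontinuous quadratic form $b:L^2(O;\mathbb R^d)\to[0,\infty]$ vanishing on $\mathcal R$ is a Mosco limit of forms $a_{\gamma_n}$ with $\gamma_n$ regular.*

*Proof.* The Moreau–Yosida approximations $b_k$ in $L^2$ are bounded $O$-forms and increase to $b$. Theorem 4 realizes $\delta a_1+b_k$. Let $\delta\to0$ and then $k\to\infty$. Mosco convergence of these forms is strong resolvent convergence, which is metrizable, so a diagonal sequence exists. ∎

## 3. Convergence of boundary responses

Fix a regular density on $O$ and a nonempty union $\Gamma_0$ of components of $\partial O$. Put $H=H^{1/2}(\Gamma_0;\mathbb R^d)$ and $V_0=\{v\in V:v|_{\Gamma_0}=0\}$.

Let $A\ge c\|e(\cdot)\|^2_{L^2}$ be a bounded form. Call $z$ *nonresonant* if $A-zm$ is nondegenerate on $V_0$. The Fredholm alternative then gives a bounded solution operator $P_A$ and a symmetric Dirichlet-to-Neumann form $\Lambda_A$:
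$$\operatorname{tr}P_Af=f,\qquad (A-zm)(P_Af,v)=\Lambda_A(f,\operatorname{tr}v)\quad(v\in V).$$
Nonresonance is stable under small norm perturbations of $A-zm$, and $P_A,\Lambda_A$ are continuous under them.

**Lemma 9.** *Let $A_n=a_\gamma+b_n\to A=a_\gamma+b$, where $\gamma$ is regular and $b_n,b$ are bounded $U$-forms. Let $I\subset[0,\infty)$ be compact and nonresonant for $A$. Assume either (i) $b_n$ increases to $b$, or (ii) $\operatorname{dist}(U,\Gamma_0)>0$.*

*Then $I$ is nonresonant for $A_n$ when $n$ is large, and $P_{A_n}\to P_A$ in the operator norm $H\to L^2$, uniformly on $I$. In case (i),*
$$\Lambda_{A_n}\le\Lambda_A+o(1)\|\cdot\|_H^2,\qquad \Lambda_{A_n}(f)\to\Lambda_A(f)\ \text{ for each }f.\tag{3.1}$$
*In case (ii), $\Lambda_{A_n}\to\Lambda_A$ in norm, uniformly on $I$.*

*Proof.* Each $v\in V_0$ has a recovery sequence $v_n\in V_0$. In case (i) take $v_n=v$. In case (ii) replace a recovery sequence $v+w_n$ by $v+\zeta w_n$, where $0\le\zeta\le1$ equals $1$ on $U$ and $0$ near $\Gamma_0$. This leaves $b_n$ unchanged and increases $a_\gamma$ by at most $o(1)$.

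If $u_n\rightharpoonup u$ and $A_n(u_n)$ is bounded, then $A_n(u_n,v_n)\to A(u,v)$. To see this, expand $\liminf A_n(v_n+tu_n)\ge A(v+tu)$ and let $t\to0^\pm$. So weak limits of solutions of bounded energy at frequencies $z_n\to z$ solve the limit equation.

Choose a bounded extension operator $\mathcal E:H\to V$. In case (ii), let its values be supported in a collar of $\Gamma_0$ at positive distance from $U$. In both cases $A_n(\mathcal Ef)\le C\|f\|^2$. Testing a solution $u_n$ of trace $f_n$ against $u_n-\mathcal Ef_n$ gives
$$A_n(u_n)\le C(\|f_n\|_H^2+\|u_n\|_{L^2}^2).$$
Solutions with $\|u_n\|_{L^2}=1$ and $f_n\to0$ would thus have a subsequence converging to a resonant mode of $A$. This proves nonresonance and uniform bounds for large $n$.

If $z_n\to z$ and $f_n\rightharpoonup f$, both $P_{A_n}(z_n)f_n$ and $P_A(z_n)f_n$ converge weakly in $V$ to $P_A(z)f$. Rellich's theorem gives the asserted convergence of $P_{A_n}$.

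Put $w=P_Af-P_{A_n}f\in V_0$. In case (i),
$$\Lambda_{A_n}(f)=(A_n-zm)(P_Af)-(A_n-zm)(w)\le\Lambda_A(f)+z\,m(w).$$
The lower Γ-limit inequality gives $\liminf\Lambda_{A_n}(f)\ge\Lambda_A(f)$. This proves (3.1).

In case (ii), choose a cutoff $\varphi$ equal to $1$ on the collar and $0$ on $U$. Testing both equations against $\varphi^2w$ gives $\|\varphi e(w)\|_{L^2}\le C\|w\|_{L^2}$. Since $(\Lambda_A-\Lambda_{A_n})(f,f')=(a_\gamma-zm)(w,\mathcal Ef')$, norm convergence follows. ∎

**Lemma 10.** *Let $\gamma$ be smooth and regular, let $b$ be a bounded $U$-form, and let $z\ge0$ be nonresonant for $A=a_\gamma+b$. There are smooth $\gamma_n\in\mathcal S(\gamma,U)$ such that $z$ is nonresonant for $A_n=a_{\gamma_n}$, (3.1) holds, and $P_{A_n}\to P_A$ in the norm $H\to L^2$.*

*Proof.* Truncate $b=\sum f_j^2$ and use Lemma 9(i). Approximate the finitely many remaining $f_j$ in norm by functionals $f_{\sigma_j}$. The resulting form is a $U'$-form for a connected open $U'\Subset U$. Apply Theorem 4 and Lemma 9(ii) with $U'$. The last two approximations change $\Lambda$ and $P:H\to L^2$ arbitrarily little in norm. ∎

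## 4. Exact realization

We now prove Theorem 2. For necessity, (1.1) gives
$$Q(f)=(a_\gamma+m)(Pf)-(z+1)m(Pf).$$
The first term is coercive by Korn's inequality and the second is compact. If $z=0$, then $Q(f,r)=a_\gamma(Pf,r)=0$ for $r\in\mathcal R$, and Korn's inequality gives coercivity modulo $\mathcal R$.

For sufficiency we stiffen the body infinitely often, ever closer to $\Sigma$. At each stage its response stays strictly below $Q$, which leaves room to absorb the approximation error. We treat $z>0$ first.

### 4.1 A nonlocal body with a given response

**Lemma 11.** *Let $z>0$ and $\Gamma_0=\partial O$. Let $Q'$ be a bounded symmetric form on $H$ that is coercive plus compact, with $zm+Q'$ positive definite on $\mathcal R$. There is a bounded form $A'\ge c\|e(\cdot)\|^2_{L^2}$, vanishing on $\mathcal R$, for which $z$ is nonresonant and $\Lambda_{A'}=Q'$.*

*Proof.* We identify rigid motions with their traces. Let $X=\{x\in V_0:m(x,\mathcal R)=0\}$. We first find an extension operator $\mathcal E$ with
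$$z\,m(\mathcal Ef,r)=-Q'(f,r)\quad(r\in\mathcal R),\qquad Q'(f)+\tfrac z2m(\mathcal Ef)\ge c\|f\|_H^2 .\tag{4.1}$$
Correct any extension operator by a finite-rank map into $C_c^\infty$ to obtain $\mathcal E_0$ satisfying the first condition. The form $Q'-\frac z2m(\mathcal E_0\cdot)$ is coercive plus compact. It therefore becomes coercive on adding a large multiple of $\|\Pi f\|^2$, for a suitable finite-rank projection $\Pi$. Choose a finite-rank $Y:H\to X$ with $m(Yf)=\|\Pi f\|^2$. Then $\mathcal E=\mathcal E_0+tY$ satisfies (4.1) for large $t$, because $m(\mathcal Ef)\ge\frac{t^2}2\|\Pi f\|^2-m(\mathcal E_0f)$.

The form $z\,m(r-\mathcal Er,r')=(zm+Q')(r,r')$ is nondegenerate on $\mathcal R$. Hence $V=\mathcal R\oplus\mathcal EH\oplus X$, with bounded projections. Define
$$A'(r+\mathcal Ef+x)=Q'(f)+z\,m(\mathcal Ef+x)+z\,m(x)+\|x\|_V^2 .$$
By (4.1) this is at least $c(\|f\|^2+\|x\|^2)$, which gives the lower bound. Also
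$$(A'-zm)(\mathcal Ef,\ r+\mathcal Ef'+x)=Q'(f,f')-z\,m(\mathcal Ef,r)=Q'(f,f'+r).$$
So $\mathcal Ef$ is a solution with the required traction.

Finally, let $w=r-\mathcal Er+x\in V_0$ be a homogeneous solution. Testing against $x$ gives $z\,m(x)+\|x\|_V^2=0$. Testing against $w$ then gives $(zm+Q')(r)=0$. So $w=0$. ∎

### 4.2 The induction

Take $O=G$ and $\Gamma_0=\partial G$. Choose connected open sets $G=G_1\supset G_2\supset\cdots$, each containing a collar of $\partial G$, such that each compact subset of $G\setminus\Sigma$ meets only finitely many of them. Shrinking collars joined by shrinking tubes around the arcs will do.

Fix a dense sequence $(f_j)$ in $H$ and an inner product $(\cdot,\cdot)$ on $\mathcal R$. Let $\iota:\mathcal R\to H$ be the trace. We identify bounded symmetric forms with self-adjoint operators.

For each ball $\beta\Subset G$, fix a linear map $\Psi:\mathcal R\to C_c^\infty(\beta;\mathbb R^d)$ with
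$$-z\,m(\Psi s,r)=(s,r)\qquad(r,s\in\mathcal R).$$
For regular $\gamma$, define $M:\mathcal R\to\mathcal R$ and a number $\epsilon$ by
$$(Ms,s')=(a_\gamma-zm)(\Psi s,\Psi s'),\qquad \epsilon(\beta,\gamma)=\big(1+\|M\|+\|\Psi\|_{\mathcal R\to L^2}^2\big)^{-1}.$$
Note that $\epsilon$ depends only on the values of $\gamma$ in $\beta$.

We construct smooth regular $\gamma_k$ for which $z$ is nonresonant, with solution operators $P_k$ and responses $\Lambda_k$, and balls $\beta_k\Subset G_k$. They will satisfy $\gamma_{k+1}\in\mathcal S(\gamma_k,G_k)$, and the gap $g_k=Q-\Lambda_k$ will satisfy
$$g_k\text{ is coercive},\qquad \|\iota^*g_k\iota\|\le4^{-k}\epsilon(\beta_k,\gamma_k),\qquad g_k(f_j)\le1/k\quad(j<k).\tag{4.2}$$

**First step.** Choose $\beta_1$ so small that $a_1-zm$ is coercive on $H_0^1(\beta_1)$. Let $G'=G\setminus\overline{\beta_1}$. For data $f$ on $\partial G$ and $h$ on $\partial\beta_1$, put
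$$Q'(f,h)=Q(f)-\theta\|f\|^2+\kappa\|h\|^2 .$$
Choose $\theta>0$ so small that $Q'$ is coercive plus compact and
$$\theta\|\iota\|^2<\tfrac14\inf_{0<c\le1}\epsilon(\beta_1,c).$$
Choose $\kappa$ so large that Lemma 11 applies on $G'$ and $a_1-zm+\kappa\|\operatorname{tr}\cdot\|^2$ is coercive on $H^1(\beta_1)$. Let $A'$ be the form given by that lemma.

By analytic Fredholm theory, $ca_1-zm+\kappa\|\operatorname{tr}\cdot\|^2$ is nondegenerate on $H^1(\beta_1)$ for all $c$ outside a discrete subset of $(0,\infty)$. Take such a $c\le1$ with $ca_1\le A'$ on $G'$. Let $A$ be the sum of $A'$ on $G'$ and $ca_1$ on $\beta_1$. Then $A-a_c$ is a bounded $G'$-form.

For $A$, the equation in $\beta_1$ decouples from $f$ and has only the zero solution. Hence $z$ is nonresonant and $\Lambda_A=Q-\theta\|\cdot\|^2$. Lemma 10 with $U=G'$ gives $\gamma_1$, equal to $c$ on $\beta_1$, that satisfies (4.2).

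**Inductive step.** Choose $\beta_{k+1}\Subset G_{k+1}\setminus\overline{\beta_k}$, and let $U=G_k\setminus\overline{\beta_{k+1}}$. This set is connected and contains $\beta_k$ and a collar of $\partial G$. We will change $\gamma_k$ only in $U$, so $\epsilon(\beta_{k+1},\gamma_{k+1})$ is already determined.

Let $\Psi,M$ belong to $(\beta_k,\gamma_k)$. Put $q=a_{\gamma_k}-zm$ and $g=(1-\theta)g_k$, with a new parameter $\theta\in(0,1)$. We want to add $g$ to the response. The form $g(\operatorname{tr}u)$ does not vanish on rigid motions, so we balance it against the inertia of $\beta_k$.

Define $L:V\to\mathcal R$ by $(Lu,s)=q(u,\Psi s)$. Then
$$Lr=r\quad(r\in\mathcal R),\qquad LP_k=0,\qquad L\Psi=M .$$
By (4.2), $\|M\|\,\|\iota^*g\iota\|<1$. So $\hat g=(g^{-1}-\iota M\iota^*)^{-1}$ is bounded and positive, and
$$b(u)=\hat g(\operatorname{tr}u-\iota Lu)$$
is a bounded $U$-form.

For $f\in H$ set $u=P_kf+\Psi\iota^*gf$. Then $\operatorname{tr}u-\iota Lu=f-\iota M\iota^*gf=\hat g^{-1}gf$. For every $v\in V$,
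$$(q+b)(u,v)=\Lambda_k(f,\operatorname{tr}v)+(\iota^*gf,Lv)+\langle gf,\operatorname{tr}v-\iota Lv\rangle=(\Lambda_k+g)(f,\operatorname{tr}v).$$

To check nonresonance, let $w\in V_0$ be a homogeneous solution for $q+b$, and put $y=-\hat g\iota Lw$. The equation reads $q(w-\Psi\iota^*y,v)=0$ for all $v\in V_0$, so $w=\Psi\iota^*y$. Hence $\hat g^{-1}y=-\iota M\iota^*y$, which means $g^{-1}y=0$. Thus $w=0$.

So $A=a_{\gamma_k}+b$ has
$$\Lambda_A=Q-\theta g_k,\qquad P_A=P_k+\Psi\iota^*g .$$
Choose $\theta$ so small that $\theta g_k$ satisfies the two inequalities of (4.2) at stage $k+1$ strictly. Now apply Lemma 10. The first part of (3.1) preserves coercivity of the gap. The second preserves the two inequalities, which involve only a finite-dimensional space. We obtain $\gamma_{k+1}$ satisfying (4.2) and
$$\|P_{k+1}-P_k-\Psi\iota^*g\|_{H\to L^2}\le2^{-k}.\tag{4.3}$$

### 4.3 The limit

Let $\pi_k=\|P_k\|_{H\to L^2}$. We have
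$$g_k(f)\le Q(f)+z\,m(P_kf)\le C(1+\pi_k)^2\|f\|^2,$$
$$\|\Psi\iota^*gf\|_{L^2}\le\|\Psi\|\,\|\iota^*g\iota\|^{1/2}g(f)^{1/2}\le2^{-k}g_k(f)^{1/2}.$$
By (4.3), $1+\pi_{k+1}\le(1+C2^{-k})(1+\pi_k)$. So $\pi_k$ and $\|g_k\|$ are bounded. By (4.2) and density, $g_k(f,f')\to0$ for all $f,f'$. Moreover
$$a_{\gamma_k}(P_kf)\le Q(f)+z\,m(P_kf)\le C\|f\|^2.\tag{4.4}$$

Let $\gamma=\sup_k\gamma_k$. It equals $\gamma_j$ outside $G_j$, so it is smooth on $G\setminus\Sigma$. Along a subsequence, $P_kf\rightharpoonup Pf$ in $V$ for every $f$. Monotonicity and (4.4) give $a_\gamma(Pf)\le C\|f\|^2$.

Fix $v\in V_\gamma$. We pass to the limit in
$$(a_{\gamma_k}-zm)(P_kf,v)=(Q-g_k)(f,\operatorname{tr}v).$$
The mass term converges. The stiffness integral over $G\setminus G_j$ converges, because $\gamma_k=\gamma_j$ there for $k\ge j$. By (4.4), the stiffness integral over $G_j$ is at most
$$C\|f\|\Big(\int_{G_j}\gamma|e(v)|^2\Big)^{1/2}$$
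in absolute value. This tends to $0$ as $j\to\infty$, uniformly in $k$. We obtain (1.1).

**The case $z=0$.** No balls are needed, and coercivity of $g_k$ is understood on $H/\mathcal R$. Start with a constant $\gamma_1$ so small that $\Lambda_1\le Q/2$. The form $b(u)=(1-\theta)g_k(\operatorname{tr}u)$ is already a $G_k$-form, and adding it gives the response $Q-\theta g_k$. All responses annihilate $\mathcal R$, so (3.1) holds with the quotient norm. Lemma 10 therefore preserves the first and third conditions in (4.2). Finally $a_{\gamma_k}(P_kf)\le Q(f)$, so the passage to the limit is the same. Theorem 2 is proved. ∎

The response does not depend on the choice of solution. If $u\in V_\gamma$ is any solution and $v\in V_\gamma$, then $v-P\operatorname{tr}v$ has zero trace. By symmetry and (1.1),
$$(a_\gamma-zm)(u,v)=(a_\gamma-zm)(u,P\operatorname{tr}v)=Q(\operatorname{tr}u,\operatorname{tr}v).\tag{4.5}$$

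### 4.4 Proof of Theorem 1

We may assume that $z$ is not a Dirichlet eigenvalue of the homogeneous body $B$. Otherwise shrink $B$ slightly: the eigenvalues vary continuously, and they increase strictly because eigenfunctions are analytic. Let $\Lambda_B$ be the response of the homogeneous body $B$.

Apply Theorem 2 to $G=B\setminus\overline D$ with $\rho=1$ and one arc. For data $f$ on $\partial B$ and $h$ on $\partial D$, use the quadratic form
$$Q\big((f,h)\big)=\Lambda_B(f)+\|h-\Pi f\|^2_{H^{1/2}(\partial D)} .$$
Here $\Pi=0$ if $z>0$. If $z=0$, $\Pi f$ is the rigid motion whose trace is the orthogonal projection of $f$ onto the rigid traces. Condition 2 of Theorem 2 holds in both cases.

For $v\in H^1(\Omega)$ with trace $f$ on $\partial B$, define
$$\hat v=v\ \text{ outside }B,\qquad \hat v=P(f,\Pi f)\ \text{ in }G,\qquad \hat v=\Pi f\ \text{ in }D .$$
Let $u$ be any finite-energy field on $\Omega$, and pair it with $\hat v$ in the form $a-zm$ of the cloaked body. The region $D$ contributes nothing, whatever its content. By (1.1), $G$ contributes $\Lambda_B(f,u|_{\partial B})$. The pairing therefore equals
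$$\int_{\Omega\setminus B}\big(\mathsf C_0e(v):e(u)-z\,v\cdot u\big)+\Lambda_B(v|_{\partial B},u|_{\partial B}).\tag{4.6}$$

If $v$ is a solution in the homogeneous body, (4.6) vanishes whenever $u|_{\partial\Omega}=0$. So $\hat v$ is a solution in the cloaked body.

Conversely, if $u$ is a solution in the cloaked body, (4.6) vanishes for all $v\in H_0^1(\Omega)$. Replace $u$ in $B$ by the homogeneous solution with the same trace. The result is a solution in the homogeneous body. ∎

## 5. Broadband cloaking

Let $G=B\setminus\overline D$, $O=\Omega\setminus\overline D$ and $\Gamma_0=\partial\Omega$. Densities equal $1$ outside $B$.

**Proposition 12.** *Let $\rho_*\in C^\infty(\overline B)$ and $\rho\in C^\infty(\overline G)$ be positive and equal to $1$ near $\partial B$. Suppose*
$$\int_G\rho|r|^2\ge\int_B\rho_*|r|^2\qquad(r\in\mathcal R).\tag{5.1}$$
*Let $I\subset[0,\infty)$ be compact and nonresonant for the body $(\Omega,\mathsf C_0,\rho_*)$. If $0\in I$, assume equality in (5.1).*

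*Then the response of that body is a norm limit, uniform on $I$, of responses of bodies $(O,\gamma_n\mathsf C_0,\rho)$. The $\gamma_n\in C^\infty(\overline O)$ are positive and equal $1$ outside $B$.*

*Proof.* We first build a nonlocal body that has the right response at all $z\in I$.

Choose smooth $\chi_1,\chi_2$ on $\overline B$ with $\chi_1^2+\chi_2^2=1$, where $\chi_1=1$ near $\partial B$ and $\chi_1$ is supported in a thin collar of $\partial B$. Choose an invertible affine map $\phi$ sending $\overline B$ into $G$, away from that collar. Set
$$Jv=\rho^{-1/2}\Big[\chi_1\rho_*^{1/2}v+|\det D\phi|^{-1/2}(\chi_2\rho_*^{1/2}v)\circ\phi^{-1}\Big],$$
with the second term extended by zero. This is an isometry $L^2(B,\rho_*)\to L^2(G,\rho)$. Both $J$ and $J^*$ are bounded on $H^1$ and are the identity near $\partial B$.

Choose a ball in $G$ disjoint from the collar and from $\phi(B)$. By (5.1) there is a linear map $K$ from $\mathcal R$ to smooth fields supported in that ball such that
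$$\|Jr+Kr\|_{L^2(G,\rho)}=\|r\|_{L^2(G,\rho)} .$$
When equality holds in (5.1), $K=0$.

Let $Y$ be the space of smooth fields on $\overline G$ that vanish near $\partial B$. Then $Jr+Kr-r\in Y$. There is an orthogonal operator $\Theta$ on $L^2(G,\rho)$ with $\Theta r=Jr+Kr$ on $\mathcal R$, such that $\Theta-\mathrm{Id}$ has finite rank and range in $Y$. To construct it, move the vectors of an orthonormal basis of $\mathcal R$ to their targets one at a time. At each step reflect in the difference between the current vector and its target. That difference lies in $Y$ and is orthogonal to the targets already reached.

For $u\in H^1(G)$, decompose orthogonally
$$\Theta u=Jv+k+y,\qquad k\in K\mathcal R,\qquad y\perp\operatorname{ran}J+K\mathcal R .$$
The map $u\mapsto(v,k,y)$ is an isomorphism onto the product of the corresponding $H^1$ spaces, and $v=u$ on $\partial B$. Define
$$b(u)=\int_B\mathsf C_0e(v):e(v)+\kappa\|y\|_{H^1(G)}^2 .$$
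If $u=r$ is rigid, then $v=r$ and $y=0$. So $b$ is a bounded $G$-form.

Let $A$ be $b$ plus the background energy outside $B$. Then $A-zm$ is the direct sum of three forms:

- the form of the body $(\Omega,\mathsf C_0,\rho_*)$;
- $-z\,m(k)$, which is nondegenerate for $z\ne0$ and absent if $K=0$;
- $\kappa\|y\|^2_{H^1}-z\,m(y)$, which is coercive for all $z\in I$ when $\kappa$ is large.

So $I$ is nonresonant for $A$, and $\Lambda_A$ is exactly the target response.

Let $\gamma^\delta$ equal $\delta$ on $G$ and $1$ outside $B$. As $\delta\to0$, $a_{\gamma^\delta}+b$ tends to $A$ in norm, so the responses converge uniformly on $I$.

For fixed $\delta\le1$, Theorem 4 gives $a_{\gamma_n}\to a_{\gamma^\delta}+b$. By bounded almost everywhere approximation and a diagonal argument, we may take $\gamma_n\ge\delta$ smooth on $\overline O$ and equal to $1$ outside $B$. Each $a_{\gamma_n}-a_{\gamma^\delta}$ is still a bounded $G$-form. Lemma 9(ii) finishes the proof. ∎

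### Proof of Theorem 3(a)

For the cavity, take $\rho_*=1$ and $\rho$ large enough for (5.1).

Now fix this cloak and add the layer $D\setminus D'$ and any admissible content. All constants below are independent of the content, of $h$, and of $z\in I$. Let $u$ be a solution with data $f$, and let $u^c$ be the cavity solution. Put
$$X=\|u\|_{H^1(O)},\qquad X'=\|u\|_{L^2(D\setminus D')} .$$
Test against the conjugate of $u-\mathcal Ef$, with $\mathcal Ef$ supported outside $B$, and take imaginary parts. Since $\min I>0$, this gives
$$hX'^2\le CX\|f\| .$$

The equation in the layer does not depend on $h$. Take a cutoff $\varphi$ equal to $1$ near $\partial D$ and $0$ near $\overline{D'}$, and a bounded $H^1$ extension $\tilde u$ of $u|_O$. Testing against the conjugate of $\varphi^2(u-\tilde u)1_D$ gives
$$\|\varphi e(u)\|_{L^2(D)}\le C(X+X').$$

Extend test functions on $O$ boundedly into the region where $\varphi=1$. The layer then acts on $O$ as a load of norm at most $Ch(X+X')$. The cavity problem is uniformly well posed on $I$, so
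$$\|u-u^c\|_{H^1(O)}\le C\big(hX+(hX\|f\|)^{1/2}\big).$$
For small $h$ this gives $X\le C\|f\|$, and then $\|u-u^c\|_{H^1(O)}\le Ch^{1/2}\|f\|$. The two responses therefore differ by at most $Ch^{1/2}$.

It remains to see that a solution exists for every $f$. The estimate shows that homogeneous solutions vanish on $O$. The problem is Fredholm and complex symmetric, and the load produced by $\mathcal Ef$ is supported in $O$. So the solvability conditions hold. ∎

### Proof of Theorem 3(b)

Centre the balls at $0$. For a radial density, the form $\int\rho|r|^2$ on $\mathcal R$ is determined by $\int\rho$ and $\int\rho|x|^2$. The mean of $|x|^2$ over $B$ is $dR_2^2/(d+2)$.

*Sufficiency.* Suppose first that $R_1^2<dR_2^2/(d+2)$. Start with a smooth positive radial density on $\overline G$ that equals $1$ near $\partial B$ and has very small total mass. Add two radial bumps, one on each side of the sphere $|x|^2=dR_2^2/(d+2)$. Their weights can be chosen positive so that the mass and second moment equal those of $B$. Equality then holds in (5.1) with $\rho_*=1$, and Proposition 12 applies.

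In the borderline case, apply the same argument to a radial $\rho_*$ that is uniformly close to $1$ and has a slightly larger mean of $|x|^2$. Its response is uniformly close to $\Lambda_0$ on $I$.

*Necessity.* Take any regular ordinary medium on $O$ that equals the background outside $B$. Suppose it is nonresonant on $[0,z_0]$ and has error at most $\varepsilon$ there. Its eigenvalues $\lambda_j$ then exceed $z_0$.

Let $r\in\mathcal R$ have coefficients $c_j$ in an $m$-orthonormal basis of eigenfunctions. Since $e(r)=0$, the solution with boundary value $r$ has coefficients $c_j\lambda_j/(\lambda_j-z)$. Therefore
$$-\frac{\Lambda(z)(r,r)}z=\sum_j\frac{\lambda_jc_j^2}{\lambda_j-z}\in\Big[m(r),\ \frac{m(r)}{1-z/z_0}\Big]\qquad(0<z<z_0).$$
The same holds for the homogeneous body. For small $\varepsilon$, take $z=\sqrt\varepsilon$ and cancel the mass outside $B$. We find
$$\int_G\rho|r|^2=\int_B|r|^2+O(\sqrt\varepsilon),$$
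with a constant independent of the medium.

Apply this to a translation, and sum it over the rotations $x_ie_j-x_je_i$. This gives
$$\int_G\rho=|B|+O(\sqrt\varepsilon),\qquad \int_G\rho|x|^2=\frac{d}{d+2}R_2^2|B|+O(\sqrt\varepsilon).$$
Since $|x|\ge R_1$ on $G$,
$$R_1^2\le\frac d{d+2}R_2^2+C\sqrt\varepsilon .$$
Letting $\varepsilon\to0$ proves the condition. ∎

## 6. What is not proved

The perfect cloak is designed for one prescribed frequency, and its modulus need not be bounded or integrable near $\Sigma$. The proofs give no useful bound on the contrast needed for a given accuracy in Theorem 3. I do not know whether a perfect cloak exists with bounded measurable ordinary coefficients, or whether a single ordinary cloak can be exact at all frequencies.

## References

1. T. Abbas, H. Ammari, G. Hu, A. Wahab, J. C. Ye, *Two-dimensional elastic scattering coefficients and enhancement of nearly elastic cloaking*, J. Elasticity 128 (2017), 203–243.
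2. G. Allaire, *Shape Optimization by the Homogenization Method*, Springer, 2002.
3. M. Briane, M. Camar-Eddine, *Homogenization of two-dimensional elasticity problems with very stiff coefficients*, J. Math. Pures Appl. 88 (2007).
4. M. Briane, J. Casado-Díaz, *Asymptotic behaviour of equicoercive diffusion energies in dimension two*, Calc. Var. PDE 29 (2007).
5. M. Camar-Eddine, P. Seppecher, *Determination of the closure of the set of elasticity functionals*, Arch. Ration. Mech. Anal. 170 (2003), 211–245.
6. R. Craster, A. Diatta, S. Guenneau, H. Hutridurga, *On near-cloaking for linear elasticity*, arXiv:1803.01360.
7. G. Dal Maso, *An Introduction to Γ-Convergence*, Birkhäuser, 1993.
8. H. Diao, U. Durdiev, *Unique determination of the Lamé parameters in three dimensions*, arXiv:2610.14741.
9. A. Greenleaf, Y. Kurylev, M. Lassas, G. Uhlmann, *Full-wave invisibility of active devices at all frequencies*, Comm. Math. Phys. 275 (2007). (Source of the finite-energy approach to singular cloaks.)
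10. F. Guevara Vasquez, G. W. Milton, D. Onofrei, *Complete characterization and synthesis of the response function of elastodynamic networks*, arXiv:0911.1501.
11. G. Hu, H. Liu, *Nearly cloaking the elastic wave fields*, J. Math. Pures Appl. 104 (2015); arXiv:1410.2525.
12. R. V. Kohn, D. Onofrei, M. S. Vogelius, M. I. Weinstein, *Cloaking via change of variables for the Helmholtz equation*, Comm. Pure Appl. Math. 63 (2010).
13. G. W. Milton, M. Briane, J. R. Willis, *On cloaking for elasticity and physical equations with a transformation invariant form*, New J. Phys. 8 (2006), 248.
14. G. W. Milton, A. V. Cherkaev, *Which elasticity tensors are realizable?*, J. Eng. Mater. Technol. 117 (1995).
15. H. Nassar, Y. Y. Chen, G. L. Huang, *Polar metamaterials: a new outlook on resonance for cloaking applications*, arXiv:1909.12437.
16. A. N. Norris, *Acoustic cloaking theory*, arXiv:0805.0080.
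17. A. N. Norris, A. L. Shuvalov, *Elastic cloaking theory*, Wave Motion 48 (2011), 525–538.
18. OpenAI, *Global uniqueness for the smooth isotropic elasticity inverse problem*, preprint, September 2026, github.com/openai/math.
19. OpenAI, *Nonuniqueness for bounded measurable scalar conductivities in three dimensions*, preprint, September 2026, github.com/openai/math.
20. F. Sozio, M. Faghih Shojaei, A. Yavari, *Optimal elastostatic cloaks*, arXiv:2212.11668.
21. A. Yavari, A. Golgoon, *Nonlinear and linear elastodynamic transformation cloaking*, Arch. Ration. Mech. Anal. 234 (2019); arXiv:1807.10403.
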